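\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[Moser-Trudinger inequalities without curvature assumptions]
{Sharp Moser-Trudinger inequalities on Riemannian manifolds without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Moser-Trudinger inequality holds with the critical Euclidean exponent on every complete Riemannian manifold of positive injectivity radius. No curvature bound is assumed, and the injectivity radius is the only geometric quantity in the estimate. Earlier results required a lower Ricci bound or non-positive sectional curvature. The proof combines integration over the geodesic flow, the reversed Hardy-Littlewood-Sobolev inequality on the line and a monotonicity formula. It yields a rearrangement principle in $W^{1,n}$ with constant one in front of the gradient, although the Euclidean isoperimetric inequality fails in this generality. As an application, we remove all curvature hypotheses from the optimal Sobolev inequality of Hebey and Vaugon in dimension three. In particular, the sharp Euclidean inequality $\|u\|_6\le K_3\|\nabla u\|_2$ holds on every complete simply connected $3$-manifold without conjugate points.
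\end{abstract}

\maketitle

\section{Introduction}

\subsection{Objectives}
Which geometric information is responsible for the sharp Moser-Trudinger inequality on a non-compact manifold? The known answers involve curvature, which is used to construct uniform charts or to compare isoperimetric profiles with the Euclidean one. We show that it suffices for geodesics of some fixed length to be minimizing. More precisely, we
\begin{itemize}
\item prove the critical Moser-Trudinger inequality on all complete manifolds with positive injectivity radius;
\item establish a substitute for the P\'olya-Szeg\H o inequality which carries Euclidean inequalities of Moser-Trudinger type to such manifolds with no loss in the exponent;
\item obtain the Sobolev inequality with the Euclidean best constant on all complete $3$-manifolds with positive injectivity radius.
\end{itemize}

\subsection{Short overview of sharp inequalities on manifolds}
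Throughout, $(M,g)$ is a smooth, connected, complete Riemannian manifold without boundary, of dimension $n\ge2$. Let $\omega_k$ be the area of the unit sphere $\mathbb S^k$, and put
$$n'=\frac n{n-1},\qquad \alpha_n=n\omega_{n-1}^{\frac1{n-1}},\qquad \Phi_n(t)=e^t-\sum_{k=0}^{n-2}\frac{t^k}{k!}.$$
Moser \cite{Moser} found $M_0=M_0(n)$ such that, for bounded open sets $\Omega\subset\R^n$,
\begin{equation}\label{moser}
\int_\Omega e^{\alpha_n|U|^{n'}}\dd x\le M_0\Vol_e(\Omega)\quad\text{if } U\in W^{1,n}_0(\Omega),\ \|\nabla U\|_n\le1.
\end{equation}
Here $\Vol_e$ is the Lebesgue measure. The whole-space version is due to Li and Ruf \cite{LR}. Its form with the exact growth condition is
\begin{equation}\label{exact}
\int_{\R^n}\frac{\Phi_n(\alpha_n|U|^{n'})}{(1+|U|)^{n'}}\dd x\le C(n)\|U\|_n^n\quad\text{if } U\in W^{1,n}(\R^n),\ \|\nabla U\|_n\le1,
\end{equation}
see Ibrahim, Masmoudi and Nakanishi \cite{IMN} for $n=2$ and Masmoudi and Sani \cite{MS} for all $n$.

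Following Krist\'aly \cite{Kr}, for $\tau>0$ we consider the norms
$$\|u\|_{0,\tau}=\big(\|\nabla_gu\|_n^n+\tau^n\|u\|_n^n\big)^{1/n},\qquad \|u\|_{1,\tau}=\|\nabla_gu\|_n+\tau\|u\|_n$$
on $W^{1,n}(M)$, and the quantities
$$S^i_{\alpha,\tau}(M,g)=\sup_{\|u\|_{i,\tau}\le1}\int_M\Phi_n(\alpha|u|^{n'})\dd v_g,\qquad i\in\{0,1\}.$$
The inequality $({\bf MT})^i_{\alpha,\tau}$ is the assertion that $S^i_{\alpha,\tau}(M,g)<\infty$. The case $i=0$ implies the case $i=1$, and both fail on every manifold if $\alpha>\alpha_n$, see \cite[Proposition 2.1]{Kr}. Sharp inequalities on closed manifolds go back to Fontana \cite{Fontana}. For non-compact manifolds there are two lines of results.

The first assumes that the \emph{Ricci curvature is bounded from below}. Krist\'aly \cite{Kr} showed that the inequality then holds for some $\alpha,\tau>0$ exactly when $\inf_x\Vol_g(B_x(1))>0$. If also $\inj(M,g)>0$, Yang \cite{Yang} reached every $\alpha<\alpha_n$, and Li and Lu \cite{LL1,LL2} reached $\alpha_n$, with the norm $\|\cdot\|_{1,\tau}$ and large $\tau$. Under the same two hypotheses, Morpurgo and Qin \cite{MQ} recently proved $({\bf MT})^0_{\alpha_n,\tau}$ for all $\tau>0$. These works on the sharp exponent use harmonic charts of uniform size, which are provided by the Ricci bound.

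The second line concerns \emph{Hadamard manifolds}, see Yang, Su and Kong \cite{YSK} and \cite[Corollary 2.2]{Kr}. The latter result is conditional on the Cartan-Hadamard conjecture, proofs of which appear in the recent preprints \cite{OAI,ADNR}; see also \cite{CGW}.

The situation below the critical exponent is similar. For $n\ge3$ let $K_n^2=\frac4{n(n-2)}\omega_n^{-2/n}$, the square of the Euclidean Sobolev constant. Hebey and Vaugon \cite{HV} proved that
\begin{equation}\label{HV}
\|u\|_{\frac{2n}{n-2}}^2\le K_n^2\big(\|\nabla_gu\|_2^2+B\|u\|_2^2\big),\qquad u\in W^{1,2}(M),
\end{equation}
holds for some $B$ if $\inj(M,g)>0$ and the curvature tensor and its covariant derivative are bounded. The weaker inequality in which the norms are not squared holds if $\inj(M,g)>0$ and the Ricci curvature is bounded on both sides, by Morpurgo, Nardulli and Qin \cite{MNQ}. Whether a lower Ricci bound suffices for this weaker inequality is asked in \cite{MQ}.

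Without curvature bounds, the classical tools are the inequalities of Berger and Kazdan \cite{BK,Berger} and the local isoperimetric inequality of Croke \cite{Croke}. Croke's constant is that of the hemisphere, so symmetrization based on it loses a fixed factor in the exponent. Some loss in the isoperimetric constant is unavoidable, see Example \ref{ex-gulliver}.

\section{Statement of main results}

From now on we assume that
\begin{equation}\label{hyp}
\inj(M,g)\ge\ell\quad\text{for some }\ell\in(0,\infty],
\end{equation}
with the convention $1/\infty=0$. The case $\ell=\infty$ is that of simply connected manifolds without conjugate points. The letter $C$ denotes positive constants that depend only on $n$.

\subsection{Theoretical results: the critical exponent}

\begin{theorem}\label{thm-MT}
If $(M,g)$ satisfies \eqref{hyp}, then $({\bf MT})^0_{\alpha_n,\tau}$ and $({\bf MT})^1_{\alpha_n,\tau}$ hold for every $\tau>0$. Moreover,
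$$S^0_{\alpha_n,\tau}(M,g)\le C\tau^{-n}\exp\big(C(\tau\ell)^{-n'}\big).$$
\end{theorem}

\begin{remark}
Theorem \ref{thm-MT} contains the first-order inequalities of \cite{Yang,LL1,MQ} and the Hadamard case. Its proof does not use the Cartan-Hadamard conjecture. For closed manifolds, its content is that the supremum is controlled by the injectivity radius alone.
\end{remark}

We deduce Theorem \ref{thm-MT} from a rearrangement principle. The usual P\'olya-Szeg\H o inequality on a manifold preserves the volumes of the level sets and loses a factor in the energy, see \cite[Lemma 2.1]{Kr}. We lose a factor in the volumes instead, which does not affect the exponent.

\begin{theorem}\label{thm-PS}
There are $c_n,C_n>0$, depending only on $n$, with the following property. Let $(M,g)$ satisfy \eqref{hyp}, and let $u$ be a compactly supported Lipschitz function with $\Vol_g(\{u\ne0\})\le c_n\ell^n$. Then there is a non-negative, radially non-increasing $U\in W^{1,n}(\R^n)$ such that
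$$\|\nabla U\|_{L^n(\R^n)}\le\|\nabla_gu\|_{L^n(M)}$$
and, for every $t\ge0$,
$$\Vol_e(\{U>t\})\le\Vol_g(\{|u|>t\})\le C_n\Vol_e(\{U>t\}).$$
\end{theorem}

For $\ell=\infty$ there is no restriction on the support, and we obtain the following.

\begin{corollary}\label{cor-exact}
If $(M,g)$ is simply connected and has no conjugate points, then
$$\int_M\frac{\Phi_n(\alpha_n|u|^{n'})}{(1+|u|)^{n'}}\dd v_g\le C\|u\|_n^n\quad\text{for all }u\in W^{1,n}(M)\text{ with }\|\nabla_gu\|_n\le1.$$
\end{corollary}

The geometry enters these results only through the next inequality, which takes the place of the isoperimetric inequality.

\begin{theorem}\label{thm-main}
There is $\kappa_n>0$, depending only on $n$, such that if $(M,g)$ satisfies \eqref{hyp}, then
\begin{equation}\label{master}
\int_Mv^nh\dd v_g\le\frac2{(n+1)\omega_n}\left(\int_M\Big(|\nabla_gv|^2+h^2+\frac{\kappa_n}{\ell^2}v^2\Big)^{\frac{n+1}4}\dd v_g\right)^2
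\end{equation}
for every compactly supported Lipschitz function $v\ge0$ and every measurable $h\ge0$.
\end{theorem}

\begin{remark}
(a) The leading constant is optimal. In $\R^n$, with $\ell=\infty$, the functions $v=(1+|x|^2)^{-1/2}$ and $h=v^3$ give equality by \eqref{integrals} below, and $v$ can be approximated by $(v-\delta)_+$.

(b) Several ingredients of the proofs are known. Lemma \ref{lem-BK} is a form of the Berger-Kazdan inequality \cite{BK}, and integrating such an inequality over the geodesic flow is Berger's method \cite{Berger}. In $\R^n$ the integrated inequality is the endpoint X-ray estimate studied by Drury \cite{Drury} and Christ \cite{Christ}, whose best constant was found by Drouot \cite{Drouot}. Differentiation in the parameter of the extremal functions is Ledoux's idea \cite{Ledoux}. We also use Maz'ya's capacitary parametrization of level sets \cite{Mazya} and the truncation argument of Lam and Lu \cite{LamLu}. The new steps are the sharp passage from integrals along geodesics to gradient norms (Lemmas \ref{lem-mean}--\ref{lem-cut}) and the monotonicity argument of Proposition \ref{prop-decay}.
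\end{remark}

\subsection{Application: the optimal Sobolev inequality in dimension three}

\begin{theorem}\label{thm-Sob}
Let $n=3$ and let $(M,g)$ satisfy \eqref{hyp}. Then
$$\|u\|_6^2\le K_3^2\Big(\|\nabla_gu\|_2^2+\frac{\kappa_3}{\ell^2}\|u\|_2^2\Big)\quad\text{for all }u\in W^{1,2}(M).$$
In particular, $\|u\|_6\le K_3\|\nabla_gu\|_2$ if $(M,g)$ is simply connected and has no conjugate points.
\end{theorem}

\begin{remark}
This answers the question of \cite{MQ} for $W^{1,2}$ in dimension three, with squared norms and with no Ricci bound. The analogous statement is false for every $n\ge4$, see Example \ref{ex-gulliver}.
\end{remark}

\section{Preliminaries}

\subsection{Generic notions}
We put $m=\frac{n+1}2$. For $\varepsilon>0$ one has
\begin{equation}\label{integrals}
\frac{2\varepsilon}{\omega_n}\int_{\R^n}\frac{{\rm d}x}{(\varepsilon^2+|x|^2)^m}=1,\qquad
\frac{2\varepsilon}{\omega_n}\int_{\R^n}\frac{\varepsilon^2\dd x}{(\varepsilon^2+|x|^2)^{m+1}}=\frac1{n+1}.
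\end{equation}
The first identity follows from the substitution $|x|=\varepsilon\tan a$, and the second by differentiating the first.

Let $SM$ be the unit tangent bundle, $\gamma_\xi$ the geodesic with initial velocity $\xi\in SM$, and $\varphi_t$ the geodesic flow. The flow preserves the Liouville measure $\mu$, which is the product of ${\rm d}v_g$ and the area measure of the fibres. Functions on $M$ are also regarded as functions on $SM$.

We write Jacobi tensors as $(n-1)\times(n-1)$ matrices in a parallel orthonormal frame normal to the geodesic. Let $J(\xi,t)=|\det A(t)|$, where $A$ is the Jacobi tensor along $\gamma_\xi$ with $A(0)=0$ and $A'(0)=I$. If $\ell<\inj(M,g)$, integration in polar coordinates gives, for $x\in M$ and measurable $F\ge0$,
\begin{equation}\label{polar}
\int_{S_xM}\int_{-\ell}^\ell F(\gamma_\xi(t))J(\xi,t)\dd t\dd\xi=2\int_{B_x(\ell)}F\dd v_g\le2\int_MF\dd v_g.
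\end{equation}

We need the sharp reversed Hardy-Littlewood-Sobolev inequality on the line.

\begin{proposition}[\cite{DZ,NN}]\label{prop-HLS}
Let $\lambda>0$. There is $c_\lambda>0$ such that, for all $H\ge0$ with $H^{2/(\lambda+2)}\in L^1(\R)$,
$$\iint_{\R^2}H(x)H(y)|x-y|^\lambda\dd x\dd y\ge c_\lambda\Big(\int_\R H^{\frac2{\lambda+2}}\dd x\Big)^{\lambda+2},$$
with equality for $H(x)=(1+x^2)^{-(\lambda+2)/2}$.
\end{proposition}

Substituting $x=\tan a$ and $y=\tan b$ in the equality case, we find
$$c_{n-1}=\frac1{\pi^n}\int_0^\pi\sin^{n-1}a\dd a=\frac{\omega_n}{\pi^n\omega_{n-1}}.$$

\begin{lemma}\label{lem-BK}
Let $\ell<\inj(M,g)$ and $\xi\in SM$, and let $f\ge0$ be integrable on $(0,\ell)$. Then
$$\Big(\int_0^\ell f\dd s\Big)^{n+1}\le\frac{\pi^n\omega_{n-1}}{\omega_n}\int_0^\ell\!\!\int_0^\ell f(s)^mf(t)^mJ(\varphi_s\xi,t-s)\dd s\dd t.$$
\end{lemma}

\begin{proof}
Choose $s_0<0$ with $\ell-s_0<\inj(M,g)$. Let $B$ be the Jacobi tensor along $\gamma_\xi$ with $B(s_0)=0$ and $B'(s_0)=I$. Then $B$ is invertible on $[0,\ell]$ and $B^TB'$ is symmetric. By differentiation,
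$$t\mapsto B(t)\Big(\int_s^t(B^TB)^{-1}\dd r\Big)B(s)^T$$
is the Jacobi tensor with value $0$ and derivative $I$ at $t=s$. Put $\beta=|\det B|^{1/(n-1)}$ and $z(s)=\int_0^s\beta^{-2}\dd r$. The function $\det^{1/(n-1)}$ is concave and $1$-homogeneous on positive definite matrices, so
$$J(\varphi_s\xi,t-s)\ge\big(\beta(s)\beta(t)|z(t)-z(s)|\big)^{n-1}.$$
Define $k$ on $(0,z(\ell))$ by $k(z(s))=f(s)\beta(s)^2$, and extend it by zero. Then $k\dd z=f\dd s$ and $k^m\dd z=f^m\beta^{n-1}\dd s$. The claim follows from Proposition \ref{prop-HLS} with $\lambda=n-1$ and $H=k^m$.
\end{proof}

\subsection{A Lagrangian on the line}
Write $(a)_k=a(a+1)\cdots(a+k-1)$. For $|p|<1$ define
$$G(p)=\sum_{k=0}^\infty\frac{(n/2)_k}{k!\,(1-2k)}\,p^{2k},\qquad q(p)=-(1-p^2)^{n/2}G'(p).$$
Then $G(0)=1$, $G'(0)=0$ and
\begin{equation}\label{G}
G-pG'=(1-p^2)^{-n/2},\qquad G''=-n(1-p^2)^{-n/2-1}.
\end{equation}
Thus $G$ is even and concave, $G\le1$, and $q\ge0$ on $[0,1)$. Since $n\ge2$, we have $G(p)\to-\infty$ as $|p|\to1$. Integrating the formula for $G''$ also gives
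\begin{equation}\label{Gbounds}
|q(p)|\le C,\qquad|G(p)|\le C(1-p^2)^{\frac{1-n}2}.
\end{equation}
On the cone $D=\{(f,w)\in\R^2:f>|w|\}\cup\{(0,0)\}$ we set
$$L(f,w)=fG(w/f),\qquad L(0,0)=0.$$
The function $L$ is $1$-homogeneous and $L(f,w)\le f$. By \eqref{G}, it is strictly increasing in $f$.

\begin{lemma}\label{lem-mean}
If $Y\in\R^n$, $h>0$ and $f=(|Y|^2+h^2)^{1/2}$, then
$$\int_{\mathbb S^{n-1}}L(f,\langle Y,\xi\rangle)\dd\xi=\omega_{n-1}h.$$
\end{lemma}

\begin{proof}
The mean of $\xi_1^{2k}$ over $\mathbb S^{n-1}$ is $(1/2)_k/(n/2)_k$, and $(1/2)_k/(1-2k)=(-1/2)_k$. For $a=|Y|/f<1$, the mean of $G(a\xi_1)$ is therefore $\sum_k(-1/2)_ka^{2k}/k!=\sqrt{1-a^2}=h/f$.
\end{proof}

\begin{lemma}\label{lem-dido}
Let $\ell<\infty$ and let $v\ge0$ be Lipschitz on $[0,\ell]$ with $v(0)=v(\ell)=0$. Let $f$ be integrable, with $(f,v')\in D$ a.e. Then
$$\int_0^\ell v^nL(f,v')\dd s\le\frac1{(n+1)\pi^n}\Big(\int_0^\ell f\dd s\Big)^{n+1}.$$
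\end{lemma}

\begin{proof}
We may assume that $R=\max v>0$. Put $T=\int_0^\ell f\dd s$ and $Q(y)=q(\sqrt{1-y^2})$ for $0<y\le1$, with $Q(0)=0$. For $z\in[0,1)$, concavity and \eqref{G} give $G(p)\le(1-z^2)^{-n/2}+G'(z)|p|$. Where $v>0$, we choose $z=\sqrt{1-v^2/R^2}$ and obtain
$$v^nL(f,v')\le R^n\big(f-Q(v/R)|v'|\big).$$
This is also true where $v=0$. By \eqref{G} and Fubini's theorem,
$$\int_0^1Q\dd y=\int_0^1ny^n\int_0^{\sqrt{1-y^2}}(1-t^2)^{-n/2-1}\dd t\dd y=\frac n{n+1}\int_0^1\frac{{\rm d}t}{\sqrt{1-t^2}}=\frac{n\pi}{2(n+1)}.$$
Since $v$ runs from $0$ to $R$ and back, $\int_0^\ell Q(v/R)|v'|\dd s\ge2R\int_0^1Q\dd y$. Hence
$$\int_0^\ell v^nL(f,v')\dd s\le R^nT-\frac{n\pi}{n+1}R^{n+1}.$$
The right-hand side is largest at $R=T/\pi$, where it equals $T^{n+1}/((n+1)\pi^n)$.
\end{proof}

The next lemma allows us to cut geodesics into short pieces with an error of second order.

\begin{lemma}\label{lem-cut}
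There is $C_0=C_0(n)>0$ with the following property. If $f>|w|$, $\delta\in\R$ and
$$\tilde f=\Big(\big(f+q(w/f)\delta\big)^2+C_0\delta^2\Big)^{1/2},$$
then $(\tilde f,w+\delta)\in D$ and $L(\tilde f,w+\delta)\ge L(f,w)$.
\end{lemma}

\begin{proof}
Let $c=L(f,w)$. For $y\ne0$, the function $L(\cdot,y)$ increases from $-\infty$ to $\infty$ on $(|y|,\infty)$. So there is a unique $\psi(y)>|y|$ with $L(\psi(y),y)=c$. Put $\psi(0)=\max\{c,0\}$. Then $\psi(w)=f$. For every $y$ and every $F\ge\psi(y)$, we have $(F,y)\in D$ and $L(F,y)\ge c$. It is therefore enough to show that $\psi(w+\delta)\le\tilde f$.

Where $\psi>0$, the function $\psi$ is smooth by the implicit function theorem. With $p=y/\psi(y)$, relations \eqref{G} give
$$\psi'=q(p),\qquad\frac{{\rm d}p}{{\rm d}y}=\frac{1-pq}\psi,\qquad q'(p)=\frac{n(1-pq)}{1-p^2},\qquad1-pq=(1-p^2)^{n/2}G.$$
Consequently, by \eqref{Gbounds},
$$0\le\tfrac12(\psi^2)''=q^2+n(1-p^2)^{n-1}G^2\le C_0.$$
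The function $\psi$ can vanish only at $y=0$, and only if $c\le0$. In that case $\psi(y)\le|y|/p_*$, where $p_*$ is the positive zero of $G$. Then $(\psi^2)'=2\psi q\to0$ as $y\to0$. In all cases $\psi^2$ is of class $C^1$ on $\R$ and its derivative is $2C_0$-Lipschitz. Thus
\[\psi(w+\delta)^2\le f^2+2fq(w/f)\delta+C_0\delta^2\le\tilde f^2.\qedhere\]
\end{proof}

\section{Proof of theoretical results}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We proceed in four steps.

\underline{\it Step 1}: {\it reductions.} We may assume that $h\in L^m(M)$, since otherwise the right-hand side of \eqref{master} is infinite. By dominated convergence it is enough to consider finite $\ell<\inj(M,g)$. Adding to $h$ a small multiple of a positive function in $L^m(M)$, we may also assume that $0<h<\infty$ everywhere.

Put $\nabla_gv=0$ on the null set where $v$ is not differentiable, and define
$$f=(|\nabla_gv|^2+h^2)^{1/2},\qquad w(\xi)=\langle\nabla_gv,\xi\rangle\quad(\xi\in SM).$$
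Then $f>|w|$. By Fubini's theorem and the invariance of $\mu$, the following holds for a.e. $\xi$: the function $f\circ\gamma_\xi$ is integrable on $(0,\ell)$, and $(v\circ\gamma_\xi)'(s)=w(\varphi_s\xi)$ for a.e. $s$.

\underline{\it Step 2}: {\it a cut-off along geodesics.} Let $\chi$ be the positive multiple of $\sin(\pi s/\ell)$ with $\int_0^\ell\chi^{n+1}\dd s=1$. For $(\xi,s)\in SM\times(0,\ell)$ let
$$\Gamma(\xi,s)=\Big(\big(\chi(s)f+q(w/f)\chi'(s)v\big)^2+C_0\chi'(s)^2v^2\Big)^{1/2},$$
where $f,w,v$ are evaluated at $\xi$. We claim that, for a suitable $\kappa_n$,
\begin{equation}\label{Gamma}
\int_0^\ell\Gamma(\xi,s)^{n+1}\dd s\le N(\xi)^{n+1},\qquad\text{where }N=\big(f^2+\kappa_n\ell^{-2}v^2\big)^{1/2}.
\end{equation}
Indeed, $\Gamma=|z+\zeta|$ for the planar vectors $z=(\chi f,0)$ and $\zeta=\chi'v\,(q(w/f),\sqrt{C_0})$. Taylor's formula gives
$$|z+\zeta|^{n+1}\le|z|^{n+1}+(n+1)|z|^{n-1}\langle z,\zeta\rangle+C\big(|z|^{n-1}|\zeta|^2+|\zeta|^{n+1}\big).$$
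For fixed $\xi$, the linear term is a constant multiple of $\chi^n\chi'$, so its integral vanishes. Since $q$ is bounded, the left-hand side of \eqref{Gamma} is at most
$$f^{n+1}+C\big(f^{n-1}(v/\ell)^2+(v/\ell)^{n+1}\big).$$
Now \eqref{Gamma} follows from the inequality $(a+b)^m\ge a^m+\frac12(a^{m-1}b+b^m)$ for $a,b\ge0$.

\underline{\it Step 3}: {\it the estimate on one geodesic.} Fix $\xi$ as in Step 1, and put $\tilde v(s)=\chi(s)v(\gamma_\xi(s))$ and $\tilde f(s)=\Gamma(\varphi_s\xi,s)$. Apply Lemma \ref{lem-cut} to the pair $(\chi f,\chi w)$ with $\delta=\chi'v$. For a.e. $s$ it gives $(\tilde f,\tilde v')\in D$ and
$$L(\tilde f(s),\tilde v'(s))\ge\chi(s)\,L(f,w)(\varphi_s\xi).$$
Lemmas \ref{lem-dido} and \ref{lem-BK} now yield
\begin{multline}\label{one}
\int_0^\ell\chi(s)^{n+1}\big(v^nL(f,w)\big)(\varphi_s\xi)\dd s\\
\le\frac{\omega_{n-1}}{(n+1)\omega_n}\int_0^\ell\!\!\int_0^\ell\Gamma(\varphi_s\xi,s)^m\Gamma(\varphi_t\xi,t)^mJ(\varphi_s\xi,t-s)\dd s\dd t.
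\end{multline}

\underline{\it Step 4}: {\it integration over $SM$.} Since $v^nL(f,w)\le v^nf\in L^1(SM)$, we may integrate \eqref{one} with respect to $\mu$ and change the order of integration. By the invariance of $\mu$ and Lemma \ref{lem-mean}, the left-hand side becomes $\omega_{n-1}\int_Mv^nh\dd v_g$.

On the right-hand side, substitute $\eta=\varphi_s\xi$ and $r=t-s$, and extend $\Gamma$ by zero for $s\notin(0,\ell)$. The double integral, integrated over $SM$, becomes
$$\int_{SM}\int_{-\ell}^\ell J(\eta,r)\int_\R\Gamma(\eta,s)^m\Gamma(\varphi_r\eta,s+r)^m\dd s\dd r\dd\mu(\eta).$$
By the Cauchy-Schwarz inequality and \eqref{Gamma}, the inner integral is at most $N(\eta)^mN(\varphi_r\eta)^m$. The function $N$ depends only on the base point. By \eqref{polar}, the whole expression is thus at most $2\big(\int_MN^m\dd v_g\big)^2$. This proves \eqref{master}.
\end{proof}

We now derive from \eqref{master} the decay of the volumes of level sets at the exact Euclidean rate.

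\begin{proposition}\label{prop-decay}
There are $c_n,C_n>0$, depending only on $n$, with the following property. Let $(M,g)$ satisfy \eqref{hyp}. Let $\rho:M\to(0,1]$ be Lipschitz and equal to $1$ outside a compact set, and suppose that
\begin{equation}\label{energy}
\int_M\psi(\rho)|\nabla_g\rho|^n\dd v_g\le\int_{\R^n}\psi(|x|)\dd x\quad\text{for all Borel }\psi\ge0.
\end{equation}
If $V_0:=\Vol_g(\{\rho<1\})\le c_n\ell^n$, then
$$\Vol_g(\{\rho<\varepsilon\})\le C_nV_0\,\varepsilon^n\quad\text{for all }\varepsilon\in(0,1].$$
\end{proposition}

\begin{proof}
Let $\Omega=\{\rho<1\}$, which we may assume to be non-empty, and let $\eta=V_0^{1/n}/\ell$. We shall choose $c_n\le1$, so that $\eta\le1$. For $\varepsilon\in(0,1]$ define on $\Omega$
$$R=(\varepsilon^2+\rho^2)^{1/2},\qquad\theta=\frac{\varepsilon^2}{R^2},\qquad{\rm d}\nu=\frac{2\varepsilon}{\omega_n}R^{-(n+1)}\dd v_g,$$
and set
$$W(\varepsilon)=\nu(\Omega),\qquad X(\varepsilon)=(n+1)\int_\Omega\theta\dd\nu,\qquad Z(\varepsilon)=\frac{\varepsilon^nW(\varepsilon)}{V_0}.$$
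These functions of $\varepsilon$ are smooth and positive. Differentiation, and the bound $R\ge\varepsilon$, give
\begin{equation}\label{XW}
X=W-\varepsilon W',\qquad Z\le2/\omega_n.
\end{equation}
We will show that $W$ is non-decreasing, up to errors which are integrable with respect to ${\rm d}\varepsilon/\varepsilon$.

\underline{\it Step 1}: {\it two integral bounds.} Put
$$b=X^{-1/n},\qquad a=\big((1-\theta)|\nabla_g\rho|^2+\theta b^2\big)^{1/2}.$$
By \eqref{energy} and \eqref{integrals}, $\int_\Omega(1-\theta)|\nabla_g\rho|^n\dd\nu\le\frac n{n+1}$. Since $t\mapsto t^{n/2}$ is convex,
\begin{equation}\label{a}
\int_\Omega a^n\dd\nu\le\int_\Omega\big((1-\theta)|\nabla_g\rho|^n+\theta b^n\big)\dd\nu\le\frac n{n+1}+\frac{b^nX}{n+1}=1.
\end{equation}
Next, by H\"older's inequality,
$$\int_\Omega R^n\dd\nu=\frac{2\varepsilon}{\omega_n}\int_\Omega R^{-1}\dd v_g\le C(\varepsilon^nW)^{\frac1{n+1}}V_0^{\frac n{n+1}}=CV_0Z^{\frac1{n+1}}.$$
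With $\sigma=\frac1{n(n+1)}$, this reads
\begin{equation}\label{R}
\ell^{-1}\|R\|_{L^n(\nu)}\le C\eta Z^\sigma.
\end{equation}

\underline{\it Step 2}: {\it a differential inequality.} On $\Omega$ let
$$v=R^{-1}-(1+\varepsilon^2)^{-1/2},\qquad h=b\varepsilon R^{-3},$$
and extend both functions by zero. Then $v$ is non-negative, Lipschitz and compactly supported. On $\Omega$ we have $v\le R^{-1}$ and $|\nabla_gv|^2+h^2=R^{-4}a^2$. Multiplying \eqref{master} by $2(n+1)\varepsilon^2/\omega_n$, we obtain
\begin{equation}\label{applied}
(n+1)b\int_\Omega(vR)^n\theta\dd\nu\le\Big(\int_\Omega\big(a^2+\kappa_n\ell^{-2}R^2\big)^{m/2}\dd\nu\Big)^2.
\end{equation}
Since $vR\ge(1-R)_+$, we have $(vR)^n\ge1-nR$. Also $\theta R\le\varepsilon$. The left-hand side of \eqref{applied} is therefore at least $b\,(X-n(n+1)\varepsilon W)$. Since $m\le n$, H\"older's and Minkowski's inequalities, together with \eqref{a} and \eqref{R}, bound the right-hand side by
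$$W^{2-\frac{2m}n}\big\|a+\sqrt{\kappa_n}\,\ell^{-1}R\big\|_{L^n(\nu)}^{2m}\le W^{1-\frac1n}\big(1+C\eta Z^\sigma\big)^{n+1}.$$
Thus the ratio $x=X/W$ satisfies
$$x^{1-\frac1n}-n(n+1)\varepsilon x^{-\frac1n}\le\big(1+C\eta Z^\sigma\big)^{n+1}.$$
Recall that $\varepsilon$, $\eta$ and $Z$ are bounded by constants depending only on $n$. If $x\ge1$, it follows that $x\le1+C_1(\varepsilon+\eta Z^\sigma)$ with $C_1=C_1(n)$. If $x<1$, this is trivial. By \eqref{XW},
\begin{equation}\label{ODE}
\frac{\varepsilon Z'}Z=n+1-x\ge n-C_1(\varepsilon+\eta Z^\sigma).
\end{equation}

\underline{\it Step 3}: {\it integration.} Choose $c_n\le1$ so small that $C_1c_n^{1/n}(2/\omega_n)^\sigma\le1$. Since $n\ge2$, \eqref{ODE} gives $\varepsilon Z'/Z\ge1-C_1\varepsilon$. Integrating over $[\varepsilon,1]$, we get $Z(\varepsilon)\le C\varepsilon$. Inserting this into \eqref{ODE} gives $\varepsilon Z'/Z\ge n-C\varepsilon^\sigma$, and a second integration yields $Z(\varepsilon)\le C\varepsilon^n$. In other words, $W\le CV_0$. Finally, $R^2<2\varepsilon^2$ on $\{\rho<\varepsilon\}$, so
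\[\Vol_g(\{\rho<\varepsilon\})\le C\varepsilon^nW(\varepsilon)\le CV_0\varepsilon^n.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-PS}]
We use the constants of Proposition \ref{prop-decay}. Replacing $u$ by $|u|$, we may assume that $u\ge0$ and $t_*:=\max u>0$. Put
$$V(t)=\Vol_g(\{u>t\}),\qquad E(t)=\frac1{\omega_{n-1}}\int_{\{u=t\}}|\nabla_gu|^{n-1}\dd\mathcal H^{n-1},\qquad y(t)=\int_0^tE^{-\frac1{n-1}}\dd r.$$
By the co-area formula, $\omega_{n-1}\int_0^\infty E\dd t=\|\nabla_gu\|_n^n$.

\underline{\it Step 1}: {\it decay of the distribution function.} Fix $0\le s<t<t_*$ and $\delta>0$. Let $y_\delta(r)=\int_s^r(E+\delta)^{-1/(n-1)}$ for $r\ge s$, and $y_\delta(r)=0$ for $r\le s$. This function is Lipschitz, and strictly increasing on $[s,\infty)$. Moreover, $(y_\delta')^{n-1}E\le1$ a.e.

Let $\rho=e^{-y_\delta(u)}$. By the chain rule and the co-area formula, for Borel $\psi\ge0$,
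\begin{align*}
\int_M\psi(\rho)|\nabla_g\rho|^n\dd v_g&=\omega_{n-1}\int_s^\infty\psi(e^{-y_\delta})e^{-ny_\delta}(y_\delta')^nE\dd r\\
&\le\omega_{n-1}\int_s^\infty\psi(e^{-y_\delta})e^{-ny_\delta}y_\delta'\dd r\le\omega_{n-1}\int_0^1\psi(r)r^{n-1}\dd r.
\end{align*}
So \eqref{energy} holds. Also $\{\rho<1\}=\{u>s\}$ and $\{\rho<e^{-y_\delta(t)}\}=\{u>t\}$. Proposition \ref{prop-decay} gives $V(t)\le C_nV(s)e^{-ny_\delta(t)}$. Let $\delta\to0$. Since $V(t)>0$, the choice $s=0$ shows that $y$ is finite on $[0,t_*)$. In general we obtain
\begin{equation}\label{quasi}
V(t)e^{ny(t)}\le C_nV(s)e^{ny(s)},\qquad0\le s<t<t_*.
\end{equation}

\underline{\it Step 2}: {\it construction of $U$.} For $t\in[0,t_*)$ let
$$V_*(t)=e^{-ny(t)}\inf_{0\le s\le t}V(s)e^{ny(s)}.$$
We may assume $C_n\ge1$. Then $V_*\le V\le C_nV_*$ by \eqref{quasi}. Define $\Lambda(t)$ by requiring that the Euclidean ball of radius $e^{-\Lambda(t)}$ have volume $V_*(t)$. Since $V_*e^{ny}$ is non-increasing, $\Lambda-y$ is non-decreasing, and hence so is $\Lambda$. With $\sup\emptyset=0$, set
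$$T(\lambda)=\sup\{t\in[0,t_*):\Lambda(t)<\lambda\},\qquad U(x)=T(-\log|x|).$$
For $0\le t<t_*$, the set $\{U>t\}$ is a ball of volume $V_*(t+)$. For $t\ge t_*$ it is empty. As $V$ is right-continuous, the two volume inequalities of the theorem follow.

\underline{\it Step 3}: {\it the energy of $U$.} Let $\lambda_1<\lambda_2$ and $t_i=T(\lambda_i)$. If $t_1<s<t<t_2$, then $\lambda_1\le\Lambda(s)\le\Lambda(t)<\lambda_2$, so $y(t)-y(s)\le\lambda_2-\lambda_1$. By H\"older's inequality,
$$(t_2-t_1)^n\le\Big(\int_{t_1}^{t_2}E^{-\frac1{n-1}}\dd r\Big)^{n-1}\int_{t_1}^{t_2}E\dd r\le(\lambda_2-\lambda_1)^{n-1}\int_{t_1}^{t_2}E\dd r.$$
Therefore $\sum_j|T(\lambda_{j+1})-T(\lambda_j)|^n/(\lambda_{j+1}-\lambda_j)^{n-1}\le\int_0^\infty E\dd r$ for every finite increasing sequence $(\lambda_j)$. By F.~Riesz's criterion, $T$ is locally absolutely continuous and $\int_\R|T'|^n\dd\lambda\le\int_0^\infty E\dd r$. Hence
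$$\int_{\R^n}|\nabla U|^n\dd x=\omega_{n-1}\int_\R|T'|^n\dd\lambda\le\|\nabla_gu\|_n^n.$$
Since $U$ is bounded and compactly supported, it belongs to $W^{1,n}(\R^n)$.
\end{proof}

By the layer cake representation, the functions in Theorem \ref{thm-PS} satisfy
\begin{equation}\label{transfer}
\int_{\R^n}F(U)\dd x\le\int_MF(|u|)\dd v_g\le C_n\int_{\R^n}F(U)\dd x
\end{equation}
for every continuous non-decreasing $F$ with $F(0)=0$.

\begin{proof}[Proof of Theorem \ref{thm-MT}]
By density and Fatou's lemma, it is enough to consider a compactly supported Lipschitz function $u\ge0$ with $0<\|u\|_{0,\tau}<1$. Put
$$\delta=\tau^n\|u\|_n^n\in(0,1),\qquad K=\max\big\{1,c_n^{-1/n}(\tau\ell)^{-1}\big\},\qquad\Omega=\{u>K\delta^{1/n}\}.$$
Chebyshev's inequality gives $\Vol_g(\Omega)\le(K\tau)^{-n}\le\min\{\tau^{-n},c_n\ell^n\}$. The function
$$w=(1-\delta)^{-1/n}(u-K\delta^{1/n})_+$$
satisfies $\|\nabla_gw\|_n\le1$ and $\{w\ne0\}=\Omega$. Apply Theorem \ref{thm-PS} to $w$. The resulting function $U$ vanishes outside a ball of volume at most $\Vol_g(\Omega)$. By \eqref{transfer} with $F(t)=e^{\alpha_nt^{n'}}-1$, and by \eqref{moser},
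$$\int_\Omega e^{\alpha_nw^{n'}}\dd v_g\le(1+C_nM_0)\Vol_g(\Omega)\le C\tau^{-n}.$$
On $\Omega$ we have $u=(1-\delta)^{1/n}w+\delta^{1/n}K$, so $u^{n'}\le w^{n'}+K^{n'}$ by H\"older's inequality. Outside $\Omega$ we have $u\le K$, and we use the bound $\Phi_n(t)\le t^{n-1}e^t$. Altogether,
$$\int_M\Phi_n(\alpha_nu^{n'})\dd v_g\le e^{\alpha_nK^{n'}}\big(C\tau^{-n}+\alpha_n^{n-1}\|u\|_n^n\big)\le C\tau^{-n}e^{\alpha_nK^{n'}}.$$
Since $K^{n'}\le1+C(\tau\ell)^{-n'}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-exact}]
Again we may assume that $u$ is Lipschitz and compactly supported. Apply Theorem \ref{thm-PS} with $\ell=\infty$. The function $F(t)=\Phi_n(\alpha_nt^{n'})/(1+t)^{n'}$ is non-decreasing, since it is the product of the non-decreasing functions $t^{-n'}\Phi_n(\alpha_nt^{n'})$ and $(t/(1+t))^{n'}$. By \eqref{transfer} and \eqref{exact},
\[\int_MF(|u|)\dd v_g\le C_n\int_{\R^n}F(U)\dd x\le C\|U\|_n^n\le C\|u\|_n^n.\qedhere\]
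\end{proof}

\section{The Sobolev inequality in dimension three: proof of Theorem \ref{thm-Sob}}

By density, we may assume that $u\in C_0^\infty(M)\setminus\{0\}$. Let $v=|u|$ and
$$\mathcal Q=\|\nabla_gv\|_2^2+\kappa_3\ell^{-2}\|v\|_2^2.$$
For $n=3$ the exponent $\frac{n+1}4$ in \eqref{master} equals $1$, so
$$\int_Mv^3h\dd v_g\le\frac1{2\omega_3}\big(\mathcal Q+\|h\|_2^2\big)^2.$$
Note that $\mathcal Q>0$, because $M$ is non-compact when $\ell=\infty$. Let $h$ be the positive multiple of $v^3$ with $\|h\|_2^2=\mathcal Q/3$. Then
$$\|v\|_6^3\Big(\frac{\mathcal Q}3\Big)^{1/2}\le\frac1{2\omega_3}\Big(\frac{4\mathcal Q}3\Big)^2,\qquad\text{that is,}\qquad\|v\|_6^3\le\frac1{\omega_3}\Big(\frac{4\mathcal Q}3\Big)^{3/2}.$$
Hence $\|u\|_6^2\le\frac43\omega_3^{-2/3}\mathcal Q=K_3^2\mathcal Q$. \hfill$\square$

\section{Examples and an open problem}

\begin{example}[{\it Products}]
Let $H$ be a Hadamard manifold whose Ricci curvature is unbounded from below, and let $P$ be a closed manifold of positive dimension. Then $H\times P$ belongs to neither class discussed in the Introduction. Its injectivity radius equals that of $P$, so Theorem \ref{thm-MT} applies.
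\end{example}

\begin{example}[{\it Curvature of both signs}]\label{ex-gulliver}
Gulliver \cite{Gulliver} constructed closed manifolds without conjugate points whose sectional curvature is positive on an open set. The universal cover of such a manifold satisfies \eqref{hyp} with $\ell=\infty$, and so do all its rescalings.

A small geodesic ball around a point of positive scalar curvature violates the Euclidean isoperimetric inequality. After rescaling, the same violation occurs at any prescribed volume. Thus \eqref{hyp} does not force the isoperimetric profile to be uniformly close to the Euclidean one at small volumes. The function $(r-d_g(x,\cdot))_+$ on such a ball $B_x(r)$ has smaller energy than its Euclidean rearrangement, so one cannot take $C_n=1$ in Theorem \ref{thm-PS}.

Finally, for $n\ge4$, inequality \eqref{HV} forces the scalar curvature to be at most a dimensional multiple of $B$, see \cite[Proposition 5.1]{Hebey}. By rescaling these examples, we see that $B$ cannot be chosen in terms of $n$ and $\ell$ alone when $n\ge4$.
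\end{example}

\begin{example}[{\it Cusps}]
A complete non-compact hyperbolic manifold of finite volume has no conjugate points, but every inequality $({\bf MT})^i_{\alpha,\tau}$ fails on it by \cite[Proposition 2.1]{Kr}. So the injectivity radius in Theorem \ref{thm-MT} cannot be replaced by the conjugate radius.
\end{example}

Inequality \eqref{master} involves the gradient to the power $\frac{n+1}2$. We have deduced from it sharp inequalities in $W^{1,p}$ for $p=n$, and for $p=2$ when $n=3$. We do not know whether the following holds.

\medskip
\noindent{\bf Problem.} {\it Let $(M,g)$ be a complete simply connected $n$-manifold without conjugate points, $n\ge3$. Does the $L^p$-Sobolev inequality hold on $(M,g)$ with the Euclidean best constant for every $p\in[\frac{n+1}2,n)$?}

\begin{thebibliography}{99}

\bibitem{ADNR} M. Agnoletto, M. F. Da Silva, S. Nardulli, R. Resende, The generalized Cartan-Hadamard conjecture, arXiv:2610.37817.

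\bibitem{Berger} M. Berger, Une borne inf\'erieure pour le volume d'une vari\'et\'e riemannienne en fonction du rayon d'injectivit\'e, Ann. Inst. Fourier 30 (1980), 259--265.

\bibitem{BK} M. Berger, J. L. Kazdan, A Sturm-Liouville inequality with applications to an isoperimetric inequality for volume in terms of injectivity radius, and to Wiedersehen manifolds, in: General Inequalities 2, Birkh\"auser, 1980, 367--377.

\bibitem{CGW} S. Chen, M. Ghomi, P. Wang, The isoperimetric inequality and CMC hypersurfaces in Cartan-Hadamard manifolds, arXiv:2609.20517.

\bibitem{Christ} M. Christ, Estimates for the $k$-plane transform, Indiana Univ. Math. J. 33 (1984), 891--910.

\bibitem{Croke} C. B. Croke, Some isoperimetric inequalities and eigenvalue estimates, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 419--435.

\bibitem{DZ} J. Dou, M. Zhu, Reversed Hardy-Littlewood-Sobolev inequality, Int. Math. Res. Not. (2015), 9696--9726.

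\bibitem{Drouot} A. Drouot, Sharp constant for a $k$-plane transform inequality, Anal. PDE 7 (2014), 1237--1252.

\bibitem{Drury} S. W. Drury, $L^p$ estimates for the X-ray transform, Illinois J. Math. 27 (1983), 125--129.

\bibitem{Fontana} L. Fontana, Sharp borderline Sobolev inequalities on compact Riemannian manifolds, Comment. Math. Helv. 68 (1993), 415--454.

\bibitem{Gulliver} R. Gulliver, On the variety of manifolds without conjugate points, Trans. Amer. Math. Soc. 210 (1975), 185--201.

\bibitem{Hebey} E. Hebey, Nonlinear Analysis on Manifolds: Sobolev Spaces and Inequalities, Courant Lecture Notes 5, 1999.

\bibitem{HV} E. Hebey, M. Vaugon, The best constant problem in the Sobolev embedding theorem for complete Riemannian manifolds, Duke Math. J. 79 (1995), 235--279.

\bibitem{IMN} S. Ibrahim, N. Masmoudi, K. Nakanishi, Trudinger-Moser inequality on the whole plane with the exact growth condition, J. Eur. Math. Soc. 17 (2015), 819--835.

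\bibitem{Kr} A. Krist\'aly, New geometric aspects of Moser-Trudinger inequalities on Riemannian manifolds: the non-compact case, J. Funct. Anal. 276 (2019), 2359--2396.

\bibitem{LamLu} N. Lam, G. Lu, Sharp Moser-Trudinger inequality on the Heisenberg group at the critical case and applications, Adv. Math. 231 (2012), 3259--3287.

\bibitem{Ledoux} M. Ledoux, On manifolds with non-negative Ricci curvature and Sobolev inequalities, Comm. Anal. Geom. 7 (1999), 347--353.

\bibitem{LL1} J. Li, G. Lu, Critical and subcritical Trudinger-Moser inequalities on complete noncompact Riemannian manifolds, Adv. Math. 389 (2021), 107915.

\bibitem{LL2} J. Li, G. Lu, Optimal Trudinger-Moser inequalities on complete noncompact Riemannian manifolds: revisit of the argument from the local inequalities to global ones, arXiv:2601.10996.

\bibitem{LR} Y. Li, B. Ruf, A sharp Trudinger-Moser type inequality for unbounded domains in $\R^n$, Indiana Univ. Math. J. 57 (2008), 451--480.

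\bibitem{MS} N. Masmoudi, F. Sani, Trudinger-Moser inequalities with the exact growth condition in $\R^N$ and applications, Comm. Partial Differential Equations 40 (2015), 1408--1440.

\bibitem{Mazya} V. Maz'ya, Sobolev Spaces, 2nd ed., Springer, 2011.

\bibitem{MNQ} C. Morpurgo, S. Nardulli, L. Qin, Sharp Sobolev inequalities on noncompact Riemannian manifolds with bounded Ricci curvature, arXiv:2602.06648.

\bibitem{MQ} C. Morpurgo, L. Qin, Sharp Sobolev and Moser-Trudinger inequalities on noncompact Riemannian manifolds with Ricci curvature bounded below, arXiv:2602.09677.

\bibitem{Moser} J. Moser, A sharp form of an inequality by N. Trudinger, Indiana Univ. Math. J. 20 (1971), 1077--1092.

\bibitem{NN} Q. A. Ng\^o, V. H. Nguyen, Sharp reversed Hardy-Littlewood-Sobolev inequality on $\R^n$, Israel J. Math. 220 (2017), 189--223.

\bibitem{OAI} OpenAI, Generalized Cartan-Hadamard isoperimetry and Euclidean equality rigidity, preprint, 2026, github.com/openai/math.

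\bibitem{YSK} Q. Yang, D. Su, Y. Kong, Sharp Moser-Trudinger inequalities on Riemannian manifolds with negative curvature, Ann. Mat. Pura Appl. 195 (2016), 459--471.

\bibitem{Yang} Y. Yang, Trudinger-Moser inequalities on complete noncompact Riemannian manifolds, J. Funct. Anal. 263 (2012), 1894--1938.

\end{thebibliography}

\end{document}
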